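\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qbar}{{\overline{\mathbb Q}}}
\newcommand{\Fbar}{{\overline{\mathbb F}}}
\newcommand{\Ghat}{\widehat{G}}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calP}{\mathcal P}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Galois groups and Galois representations of type $E_6$ over $\QQ$}
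\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a compatible system of $\ell$-adic representations of $\Gal(\Qbar/\QQ)$ in which every member is de Rham at $\ell$ and has Zariski dense image in the simply connected group of type $E_6$. Such systems were previously known over CM fields. We also show that for every odd prime $p$, at least one of the simple groups $E_6(p)$ and ${}^2E_6(p)$ is the Galois group of a regular extension of $\QQ(t)$, and that each of them is for a set of primes of density at least $127/128$. Both results come from one family of rigid triples, parametrized by a maximal torus. No character tables or machine computations are used.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $G$ be the split simply connected group of type $E_6$ and set $\Gal_\QQ:=\Gal(\Qbar/\QQ)$. Serre asked whether exceptional groups arise as Galois groups of motives \cite[\S8.8]{Se94}. Dettweiler and Reiter \cite{DR} and Yun \cite{Yun} gave examples of types $G_2$, $E_7$ and $E_8$.

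Type $E_6$ is different from the other exceptional types because $-1$ is not in its Weyl group. The geometric representations of $\Gal_\QQ$ constructed by Patrikis \cite{Pat} have the disconnected monodromy group $E_6\rtimes\ZZ/2\ZZ$. Boxer, Calegari, Emerton, Levin, Madapusi Pera and Patrikis \cite{BCE} obtain compatible systems with monodromy group $G$ over CM fields. Tang \cite{Tang} constructs $\ell$-adic representations of $\Gal_\QQ$ with dense image in $G$ for large $\ell$, but these are not known to be geometric or to lie in compatible systems. Our first theorem solves the existence problem for compatible systems over $\QQ$. For a place $\lambda$ of $\Qbar$ above a prime $\ell$, write $\Qbar_\lambda$ for the corresponding algebraic closure of $\QQ_\ell$.

\begin{thm}\label{T:system}
There is an integer $N\geq 1$ and, for every finite place $\lambda\mid\ell$ of $\Qbar$, a continuous representation $\rho_\lambda\colon \Gal_\QQ\to G(\Qbar_\lambda)$ such that the following hold.
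\begin{enumerate}
\item[(i)] The representation $\rho_\lambda$ is unramified away from $N\ell$ and is de Rham at $\ell$.
\item[(ii)] For each prime $q\nmid N$, there is an element of $G(\Qbar)$ that is conjugate to the semisimple part of $\rho_\lambda(\Frob_q)$ for all $\lambda\nmid q$.
\item[(iii)] The image of $\rho_\lambda$ is Zariski dense in $G$ for every $\lambda$.
\end{enumerate}
\end{thm}

We now turn to finite groups. We say that a finite group \emph{occurs regularly} over $\QQ$ if it is the Galois group of an extension of $\QQ(t)$ in which $\QQ$ is algebraically closed. It is then a Galois group over every number field by Hilbert's irreducibility theorem. This is known for $G_2(p)$ with $p\geq 5$ by work of Thompson and of Feit and Fong (see \cite[II \S8]{MM}), for $F_4(p)$ with $p\geq 5$ \cite{GLY}, and for $E_8(p)$ with $p\geq 7$ \cite{Yun,GM}. The realizations of type $E_6$ that we know of are due to Malle and require a congruence modulo $19$. For example, he treats $E_6(p)$ for primes $p\equiv 4,5,6,9,16,17\pmod{19}$, which have density $1/3$; see \cite{Mal} and \cite[II \S8]{MM}.

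Consider the set of discriminants
\[
\calD:=\{-4,\,-7,\,-8,\,-11,\,-15,\,-19,\,-20\}.
\]

\begin{thm}\label{T:finite}
Let $p$ be an odd prime.
\begin{enumerate}
\item[(i)] If $p$ splits in $\QQ(\sqrt D)$ for some $D\in\calD$, then $E_6(p)$ occurs regularly over $\QQ$.
\item[(ii)] If $p$ is inert in $\QQ(\sqrt D)$ for some $D\in\calD$, then ${}^2E_6(p)$ occurs regularly over $\QQ$.
\end{enumerate}
Both statements hold for the simple groups and for the simply connected groups.
\end{thm}

The seven elements of $\calD$ are independent modulo squares, and no odd prime ramifies in $\QQ(\sqrt{-4})$. This gives the following.

\begin{cor}
For every odd prime $p$, at least one of the simple groups $E_6(p)$ and ${}^2E_6(p)$ is a Galois group over $\QQ$. Each of them is a Galois group over $\QQ$ for a set of primes of density at least $127/128$.
\end{cor}

\begin{remark}\hfill
\begin{enumerate}
\item[(i)] Theorem~\ref{T:finite} realizes both groups for all odd $p<1319$. It does not finish the inverse Galois problem in type $E_6$: for each of the two families it misses $p=2$ and a set of primes of density $1/128$.
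\item[(ii)] The Fontaine--Mazur conjecture predicts that the representations of Theorem~\ref{T:system} occur in the cohomology of a variety over $\QQ$. We do not prove this. The systems over CM fields in \cite{BCE} are known to be motivic.
\end{enumerate}
\end{remark}

\subsection{Overview}
We use the rigidity method in the extension $\Ghat$ of $G$ by its graph automorphism. Adjoining an automorphism in order to make a class rational is a standard device \cite{MM}. Our triples consist of a regular element and of elements from two classes whose dimension is that of a Borel subgroup. The triples of \cite{DR,Yun,GM,GLY} have the same shape, with a regular unipotent element. Here the semisimple part of the regular element is allowed to vary.

In \S\ref{S:cells}, we study how the two classes meet the Bruhat cells. The technique comes from Springer's work on involutions \cite{Spr} and from the theory of spherical conjugacy classes \cite{CCC,Lu}. In \S\ref{S:rigid}, we deduce rigidity by showing that only the open cell contributes; a reduction to an open orbit also underlies the automorphic argument of \cite{Yun}. In \S\ref{S:generation}, we determine the group generated by a triple. The seven discriminants come from torsion elements given in \S\ref{S:torsion}. The theorems are proved in \S\ref{S:proofs}.

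\subsection{Notation}
In \S\S\ref{S:cells}--\ref{S:torsion}, we work over an algebraically closed field $k$ and identify groups with their $k$-points. Fix a pinning of $G$, with Borel subgroup $B=TU$, root system $\Phi$, Weyl group $W$ and simple roots $\alpha_1,\dots,\alpha_6$ numbered as in Bourbaki. For a root $\alpha$, we have the reflection $r_\alpha$, the root subgroup $U_\alpha=u_\alpha(k)$ and the group $S_\alpha:=\langle U_\alpha,U_{-\alpha}\rangle\cong\SL_2$. Let $\beta$ be the highest root.

Let $\g$ be the Lie algebra of $G$ and let $V$ be one of its two minuscule modules of dimension $27$. The center $Z$ of $G$ acts on $V$ by cube roots of unity. A \emph{root element} is a conjugate $u$ of $u_\beta(1)$. It lies in a unique conjugate of $U_\beta$, which we call its root subgroup, and $u-1$ has rank $6$ on $V$.

Let $\tau$ be the pinned automorphism of order $2$ and set $\Ghat:=G\rtimes\langle\tau\rangle$. Elements of $G\tau$ are called \emph{outer}. We have $N_{\Ghat}(T)/T=\pm W$, and outer elements map to $-W$. The roots fixed by $\tau$ form a system of type $D_4$ containing $\beta$, and $\tau$ centralizes $S_\alpha$ for each such root. We write $z=z_sz_u$ for the Jordan decomposition and $\sim$ for conjugacy under $G$.

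\section{Bruhat cells}\label{S:cells}

An outer element $g$ lies in $U\,m(g)\,U$ for a unique $m(g)\in N_{\Ghat}(T)$. Let $\sigma(g)\in -W$ be the image of $m(g)$. We call $g$ \emph{big} if $\sigma(g)=-1$.

Fix $\theta\in N_{\Ghat}(T)$ with image $-1$. It acts on $G$ as a Chevalley involution. So $\theta^2$ lies in $Z$ and is inverted by $\theta$, which gives $\theta^2=1$. All elements of $\theta T$ are conjugate under $T$. Define
\[
\calC_1:=\text{the $G$-class of }\theta,\qquad \calC_2:=\text{the $G$-class of }\tau u_\beta(1).
\]
Both classes are stable under conjugation by $\Ghat$, and the closure $\overline{\calC}_2$ contains $\tau$.

If $\operatorname{char}k\neq 2$, then both classes have dimension $42=\dim B$. Indeed, $\theta$ fixes a subspace of $\g$ of dimension $36$. The centralizer of $\tau$ is of type $F_4$ and has dimension $52$, and in it $u_\beta(1)$ is a long root element, whose class has dimension $16$.

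\subsection{The open cell}

\begin{lemma}\label{L:triple}
Let $J$ be a set of three mutually orthogonal roots. There is a $g\in\calC_2$ such that $\sigma(g)=-\prod_{\alpha\in J}r_\alpha$ and $m(g)$ centralizes $S_\alpha$ for all $\alpha\in J$.
\end{lemma}
\begin{proof}
The roots $\alpha_4$, $\alpha_3+\alpha_4+\alpha_5$ and $\alpha_1+\alpha_3+\alpha_4+\alpha_5+\alpha_6$ form a set $J_0$ which, together with $\beta$, is an orthogonal basis of the fixed space of $\tau$. Therefore, $\tau r_\beta=-\prod_{\alpha\in J_0}r_\alpha$.

Choose a unipotent $v\in S_\beta$ that lies in neither $U_\beta$ nor $U_{-\beta}$. Then $\tau v\in\calC_2$. For each sign, we have $\tau v\in U_{\pm\beta}\,m_\pm\,U_{\pm\beta}$, where $m_\pm\in\tau S_\beta$ normalizes $T$ and has image $\tau r_\beta$. The elements $m_\pm$ centralize $S_\alpha$ for $\alpha\in J_0$.

The roots orthogonal to one root form an $A_5$, and those orthogonal to two orthogonal roots form an $A_3$. So $W$ is transitive on orthogonal triples of roots. Take $w\in W$ with $wJ_0=J$. One of the roots $\pm w\beta$ is positive, so the conjugate of $\tau v$ by a representative of $w$ has the required properties.
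\end{proof}

We will twice use that the simple roots are partitioned into the two orthogonal triples
\begin{equation}\label{E:partition}
\{\alpha_1,\alpha_4,\alpha_6\}\quad\text{and}\quad\{\alpha_2,\alpha_3,\alpha_5\}.
\end{equation}

\begin{lemma}\label{L:big}\hfill
\begin{enumerate}
\item[(i)] In every characteristic, $\calC_2$ contains a big element.
\item[(ii)] For $m\in\theta T$ and $n\in U$, the centralizer of $mn$ in $B$ is $\{t\in T: t^2=1,\ tn=nt\}$.
\item[(iii)] If $\operatorname{char}k\neq2$ and $i\in\{1,2\}$, then the big elements of $\overline{\calC}_i$ form a single $B$-orbit. It is dense and lies in $\calC_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\omega_1,\dots,\omega_6$ be the fundamental weights. The condition $\sigma(g)\omega_j=-\omega_j$ is open, since it says that the highest weight matrix coefficient for $\omega_j$ does not vanish at $\theta g$. It holds for some $g\in\calC_2$, by Lemma~\ref{L:triple} applied to the triple in (\ref{E:partition}) that omits $\alpha_j$. Since $\calC_2$ is irreducible, some element satisfies all six conditions. This proves (i).

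An element of $B$ that centralizes $g=mn$ lies in $B\cap gBg^{-1}=T$, and $tgt^{-1}=t^2m\cdot tnt^{-1}$ for $t\in T$. This gives (ii). Every big element is $U$-conjugate to one of the form $mn$, so its $B$-orbit has dimension $42$. Such an orbit in $\overline{\calC}_i$ is open, and (iii) follows from irreducibility.
\end{proof}

\subsection{The other cells}
From now on, assume that $\operatorname{char}k\neq 2$. If $g$ is outer and $\alpha$ is a root fixed by $\sigma(g)$, let $c_\alpha(g)$ be the scalar by which $m(g)$ acts on $\g_\alpha$.

Call a non-empty set $J$ of simple roots \emph{special} if the longest element $w_J$ of $W_J$ acts as $-1$ on $J$. A special set consists of mutually orthogonal roots or is of type $D_4$. Let $U_JL_J$ be the standard parabolic subgroup of a special $J$. The set
\[
\Omega_J:=\{g:\sigma(g)\in -W_J\}=U_J\cdot\theta L_J\cdot U_J
\]
is open in $G\tau$ and is isomorphic to the product of the three factors. The middle factor of $g\in\Omega_J$ acts on the adjoint group $L_J^{\mathrm{ad}}$, and this automorphism is inner because $J$ is special. We obtain a morphism
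\[
\pi_J\colon\Omega_J\to L_J^{\mathrm{ad}}
\]
that takes $B$-conjugate elements to conjugate elements. If $\sigma(g)=-w_J$, then the roots fixed by $\sigma(g)$ are the roots of $L_J$. In this case, $\pi_J(g)$ lies in the standard Borel subgroup and each such root $\alpha$ takes the value $c_\alpha(g)$ on its torus part.

\begin{lemma}\label{L:Levi}
Let $J$ be special.
\begin{enumerate}
\item[(i)] For $g\in\overline{\calC}_1\cap\Omega_J$, the semisimple part of $\pi_J(g)$ has order $2$.
\item[(ii)] For $g\in\overline{\calC}_2\cap\Omega_J$, the element $\pi_J(g)$ is unipotent.
\item[(iii)] If $mn\in\calC_2$ with $m\in\theta T$ and $n\in U$, then $n$ has a non-trivial component in $U_\alpha$ for every simple root $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a regular class function $f$ on $L_J^{\mathrm{ad}}$, the function $f\circ\pi_J$ is constant on the dense $B$-orbit of $\overline{\calC}_i$, and hence on $\overline{\calC}_i\cap\Omega_J$. So for each $J$, it suffices to check (i) and (ii) for one element $g$. For (i), take $g=\theta$.

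If $J$ is an orthogonal triple, then (ii) holds for the element of Lemma~\ref{L:triple}. Suppose that $J$ is of type $D_4$. The roots fixed by $\tau$ are those lying in a subspace, so they are $W$-conjugate to the roots of $L_J$. Hence some $N_G(T)$-conjugate $g$ of $\tau$ has $\sigma(g)=-w_J$ and $\pi_J(g)=1$.

Now take $g=mn$ as in (iii). For any set $J$ of orthogonal simple roots, we have $\pi_J(g)=(\pi_{\{\alpha\}}(g))_{\alpha\in J}$. The two triples in (\ref{E:partition}) show that $\pi_{\{\alpha\}}(g)$ is unipotent for every simple root $\alpha$, which proves (ii) in the remaining cases. If the component of $n$ in $U_\alpha$ were trivial, then $\pi_{\{\alpha\}}(g)=\pi_{\{\alpha\}}(m)$ would have order $2$. This proves (iii).
\end{proof}

\begin{lemma}\label{L:signs}
Let $g$ be an outer element with $\sigma(g)^2=1$ and $\sigma(g)\neq-1$.
\begin{enumerate}
\item[(i)] If $g\in\overline{\calC}_1$, then $c_\alpha(g)=-1$ for some root $\alpha$ fixed by $\sigma(g)$.
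\item[(ii)] If $g\in\overline{\calC}_2$, then $c_\alpha(g)=1$ for every root $\alpha$ fixed by $\sigma(g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $\sigma:=\sigma(g)$. We use descending induction on its length, i.e., on the number of positive roots that it makes negative.

Suppose that there is a simple root $\gamma$ with $\sigma\gamma>0$ and $\sigma\gamma\neq\gamma$. Since $\sigma^2=1$, the length of $r_\gamma\sigma r_\gamma$ exceeds that of $\sigma$ by $2$. For a representative $\dot r$ of $r_\gamma$, we thus have $m(\dot rg\dot r^{-1})=\dot r\,m(g)\,\dot r^{-1}$. The lemma for $g$ follows from the lemma for $\dot rg\dot r^{-1}$.

Otherwise, every simple root is either fixed or made negative by $\sigma$. Let $J$ be the set of those that are fixed. Then $\sigma w_J$ makes the roots in $J$ negative. For a simple root $\gamma\notin J$, the root $\sigma w_J\gamma$ is congruent modulo the span of $J$ to $\sigma\gamma$, which is negative and not in that span; so it is negative too. Since $\sigma w_J\in-W$, we deduce that $\sigma=-w_J$. Thus $J$ is special, and the lemma follows from Lemma~\ref{L:Levi}.
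\end{proof}

\section{Rigidity}\label{S:rigid}

For $s\in T$, define
\[
\calP(s):=\{(x,y)\in\overline{\calC}_1\times\overline{\calC}_2 : \text{the semisimple part of $xy$ is $G$-conjugate to $s$}\}.
\]

\begin{prop}\label{P:rigid}
Suppose that $\alpha(s)\neq-1$ for all roots $\alpha$.
\begin{enumerate}
\item[(i)] If $(x,y)\in\calP(s)$ and $xy\in B$, then $x$ and $y$ are big.
\item[(ii)] The set $\calP(s)$ is a single $G$-orbit and lies in $\calC_1\times\calC_2$. For any $y=mn\in\calC_2$ with $m\in\theta T$ and $n\in U$, it contains $(ms^{-1},y)$.
\item[(iii)] Take $(x,y)\in\calP(s)$ and set $z:=xy$. Then $(x,y)$ has trivial centralizer in $G$, and $z_u$ is regular in $C_G(z_s)$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $xy\in s'U$ with $s'\in T$; then $s'$ is $W$-conjugate to $s$. Since $x^2=1$, we have $\sigma(x)^2=1$ and $m(y)=m(x)s'$. So $\sigma(y)=\sigma(x)$, and $c_\alpha(y)=c_\alpha(x)\alpha(s')$ for each root $\alpha$ fixed by $\sigma(x)$. If $\sigma(x)\neq-1$, then Lemma~\ref{L:signs} gives a root with $\alpha(s')=-1$. This proves (i).

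Fix $y_0=mn$ as in (ii); it exists by Lemma~\ref{L:big}(i). Set $x_0:=ms^{-1}\in\calC_1$. We have $x_0y_0=sn$, so $(x_0,y_0)\in\calP(s)$. Any pair in $\calP(s)$ is $G$-conjugate to a pair $(x,y)$ with $xy\in sU$, and we claim that such a pair is $B$-conjugate to $(x_0,y_0)$. By (i) and Lemma~\ref{L:big}(iii), we may conjugate by $B$ so that $y=y_0$. Then $x=x_0n'$ with $n'\in U$. The equation $x^2=1$ reads $(x_0n'x_0^{-1})\,n'=1$. The first factor lies in the group opposite to $U$, so $n'=1$. This proves the claim and (ii).

For (iii), we may take $(x,y)=(x_0,y_0)$. Let $A$ be its centralizer in $G$ and define
\[
\mathcal B:=\{gB\in G/B: g^{-1}zg\in sU\}.
\]
The group $A$ acts transitively on $\mathcal B$ by the claim. By Lemmas~\ref{L:big}(ii) and \ref{L:Levi}(iii), an element of $A\cap B$ is central of order at most $2$, and so is trivial. The action is thus simply transitive. On the other hand, $\mathcal B$ is the variety of Borel subgroups of the connected group $C_G(z_s)$ that contain $z_u$. It is projective and connected \cite[\S3.9]{St74}. By Borel's fixed point theorem, a Borel subgroup of $A^\circ$ is trivial, so $A$ is finite. Therefore $\mathcal B$ is a point, which gives both assertions.
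\end{proof}

\section{Generation}\label{S:generation}

\begin{defn}\label{D:admissible}
An element $s\in T$ is \emph{admissible} if the following hold:
\begin{enumerate}
\item[(a)] $\alpha(s)\neq-1$ for all roots $\alpha$, i.e., $-1$ is not an eigenvalue of $s$ on $\g$,
\item[(b)] $\det(t-s\mid V)$ is not a polynomial in $t^3$,
\item[(c)] there is no $c\in Z$ for which $s$ and $cs^{-1}$ have the same characteristic polynomial on $V$.
\end{enumerate}
\end{defn}

\subsection{Connected subgroups}
We use the following case of a theorem of Liebeck and Seitz \cite[Theorem~1 and \S10]{LS}; in characteristic $0$ it goes back to Dynkin.

\begin{thm}[Liebeck--Seitz]\label{T:LS}
Let $X\neq 1$ be a proper closed connected subgroup of $G$ that is maximal among the proper closed connected subgroups normalized by $N_{\Ghat}(X)$. Then $X$ is parabolic, or is reductive of rank $6$, or satisfies $C_G(X)=Z$ and one of the following:
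\begin{itemize}
\item $X$ is of type $A_2$, $G_2$, $C_4$ or $F_4$, and its multiset of weights on $V$ is stable under negation,
\item $X=\SL_3\times G_2$, and $V$ has composition factors $3\otimes 7$ and $6\otimes 1$, labelled by dimension.
\end{itemize}
\end{thm}

\begin{prop}\label{P:generate}
Let $s$ be admissible, take $(x,y)\in\calP(s)$, and set $\Gamma:=\langle x,y\rangle$. Then the root subgroups of the $\Gamma$-conjugates of the root element $y^2$ generate $G$. In particular, $\Gamma$ is Zariski dense in $\Ghat$ if $\operatorname{char}k=0$.
\end{prop}
\begin{proof}
These root subgroups generate a closed connected subgroup normalized by $\Gamma$. Suppose that it is proper, and enlarge it to a proper closed connected subgroup $X$ that is maximal among those normalized by $\Gamma$. Theorem~\ref{T:LS} applies to $X$. Set $z:=xy$.

\medskip\noindent\emph{Case 1: $X$ is parabolic.}
We may assume that $X$ is standard. It is normalized by an outer element, so $N_{\Ghat}(X)=X\langle\tau\rangle$ and $X$ is the parabolic subgroup of a non-trivial cocharacter $\mu$ fixed by $\tau$. The limit of $\mu(a)(x,y)\mu(a)^{-1}$ as $a\to 0$ exists, lies in $\calP(s)$, and is centralized by $\mu$. This contradicts Proposition~\ref{P:rigid}(iii).

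\medskip\noindent\emph{Case 2: $X$ is reductive of rank $6$.}
First suppose that $z\in X$. After conjugating, $z$ lies in a Borel subgroup $B_X$ of $X$ with $B_X\subseteq B$. The element $x$ is big by Proposition~\ref{P:rigid}(i), so after conjugating by $U$ we have $x\in\theta T$. The group $B_X\cap xB_Xx^{-1}$ contains a maximal torus of $X$ and lies in $B\cap xBx^{-1}=T$. Hence $T\subseteq X$. Write $z=tn$ with $t\in T$ and $n\in U$, so that $y=(xt)n$ and $n\in X$. The group $X\cap U$ is normalized by $T$, so it is a product of root subgroups. By Lemma~\ref{L:Levi}(iii), it contains $U_\alpha$ for all simple $\alpha$. This forces $X=G$, a contradiction. So $z\notin X$.

Let $\Psi\neq\emptyset$ be the root system of $X$. By maximality, either $\Psi$ has rank $6$, and so is $A_1A_5$ or $A_2^3$, or it is a Levi subsystem that is orthogonal to no root, and so is $D_5$, $D_4$, $A_4A_1$, $A_2^2A_1$ or $A_2A_1^2$. The last three are not maximal: adjoin all roots orthogonal to the unique component of type $A_1$, $A_1$ or $A_2$, respectively. The group $N_G(X)/X$ is trivial for $A_1A_5$ and $D_5$, and is the symmetric group of degree $3$ for $A_2^3$ and $D_4$.

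Suppose that $z$ has order $3$ in $N_G(X)/X$. It then cyclically permutes three summands of $V$ of dimension $9$; these are irreducible for $A_2^3$ and are of the form $1\oplus 8$ for $D_4$. This contradicts (b).

So $z$, and hence $z_s$, has order $2$ in $N_G(X)/X$. By \cite[Theorem~7.5]{St68}, $z_s$ normalizes a Borel subgroup of $X$ and a maximal torus $T'$ in it. It acts on $T'$ as a Weyl group element of order $2$, so it has the eigenvalue $-1$ on the Lie algebra of $T'$. This contradicts (a).

\medskip\noindent\emph{Case 3: $X$ has rank less than $6$.}
Again $z_s$ normalizes a Borel subgroup of $X$ and a maximal torus in it. A graph automorphism of a factor of type $A_2$ would have the eigenvalue $-1$ on the Lie algebra of this torus. So by (a), $z_s$ induces an inner automorphism of $X$, and $z_s\in ZX$. If $X$ is simple, then the symmetry of its weights contradicts (c).

We are left with $X=\SL_3\times G_2$. If a unipotent element $v\in X$ has non-trivial component in $\SL_3$, then $v-1$ has rank at least $7$ on $3\otimes 7$. Hence $y^2\in G_2$, and $x$ and $y$ act on $\SL_3$ with order at most $2$. Both automorphisms are outer, since they carry $V$ to its dual and the restriction of $V$ to $\SL_3$ is not self-dual. They are therefore given by non-degenerate symmetric bilinear forms on $k^3$, and $z$ acts on $\SL_3$ as conjugation by an operator $h$ that carries one form to the other.

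The generalized eigenspaces of $h$ are orthogonal for both forms. If there were more than one, a suitable choice of signs on them would give a non-trivial element of $\SL_3$ commuting with $x$ and $y$, against Proposition~\ref{P:rigid}(iii). So $z_s$ centralizes $\SL_3$ and lies in $Z\cdot G_2$. Semisimple elements of $G_2$ are conjugate to their inverses, and we again contradict (c).
\end{proof}

\subsection{Finite subgroups}
Subgroups generated by root elements are studied in general in \cite{LS94}. For the case we need, there is a short direct argument.

\begin{lemma}\label{L:finite}
Let $k=\Fbar_p$ with $p$ odd, and let $F$ be the Frobenius map of an $\FF_p$-form of $G$. Let $H$ be a subgroup of $G^F$. If the root subgroups of the root elements in $H$ generate $G$, then $H=G^F$.
\end{lemma}
\begin{proof}
Each $e$ in the $G$-orbit of a non-zero vector of $\g_\beta$ determines a root element $\exp(e)$, which acts on $V$ as $1+e$ and on $\g$ as $1+\ad e+\frac12(\ad e)^2$. Let $\Sigma\subseteq\g^F$ be the set of such $e$ with $\exp(e)\in H$. The $k$-span of $\Sigma$ is stable under $H$. For $e\in\Sigma$, it is thus stable under $\ad e=\frac12(\Ad\exp(e)-\Ad\exp(-e))$, and hence under $\exp(ke)$. So it is stable under $G$. It then contains all root vectors and their brackets, and these span $\g$ because $G$ is simply connected. Therefore, $\Sigma$ spans $\g^F$ over $\FF_p$.

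Fix $e\in\Sigma$. The stabilizer of the line $ke$ is a parabolic subgroup; let $Q$ be its unipotent radical. Any $f\in\Sigma$ is, together with $e$, a root vector for some maximal torus. We call $f$ \emph{opposite} to $e$ if the two roots sum to $0$. The vectors that are not opposite to $e$ lie in a hyperplane, so some $e'\in\Sigma$ is opposite to $e$. The group $S:=\langle\exp(ke),\exp(ke')\rangle\cong\SL_2$ gives an $F$-stable grading $\g=\bigoplus_{i=-2}^{2}\g_i$ with $\g_2=ke$ and $\g_{-2}=ke'$. We have $Q/\exp(ke)=\g_1$. Let $A\subseteq\g_1^F$ be the image of $H\cap Q$; it is an $\FF_p$-subspace.

We claim that $[e,f_{-1}]\in A$ for all $f\in\Sigma$, where $f_{-1}$ is the component of $f$ in $\g_{-1}$. If $f$ is not opposite to $e$, then by Chevalley's relations the commutator of $\exp(e)$ and $\exp(f)$ lies in $Q$ and has image $\pm[e,f_{-1}]$.

Now suppose that $f$ is opposite to $e$. Then $f=c\Ad(v)e'$ for unique $c\in k^\times$ and $v\in Q$, and both are fixed by $F$. The group $H$ contains $S^F=\SL_2(\FF_p)$, and hence the central involution $\iota$ of $S$. In the same way, it contains the central involution $v\iota v^{-1}$ of $\langle\exp(ke),\exp(kf)\rangle$. Since $\iota$ acts as $-1$ on $\g_1$, the element $v\iota v^{-1}\iota\in H\cap Q$ has image $2\bar v$, where $\bar v$ is the image of $v$. So $\bar v\in A$. Finally, $[e,f_{-1}]=c[e,[\bar v,e']]=c[\bar v,[e,e']]$ lies in $\FF_p\bar v$. This proves the claim.

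The map $\ad e\colon\g_{-1}\to\g_1$ is bijective, so $A=\g_1^F$ and $H\supseteq Q^F$. By symmetry, $H$ contains the $\FF_p$-points of the opposite unipotent radical. These two groups generate $G^F$, by \cite[Proposition~6.2]{BT} and \cite[Theorem~12.4]{St68}.
\end{proof}

\section{Torsion elements}\label{S:torsion}

For $D\in\calD$, let $\chi_D\colon(\ZZ/D\ZZ)^\times\to\{\pm1\}$ be the character of $\QQ(\sqrt D)$. Note that $\chi_D(-1)=-1$.

\begin{lemma}\label{L:torsion}
Take $D\in\calD$ with $2D\neq 0$ in $k$. If $\operatorname{char}k=3$, assume that $D\in\{-4,-8\}$. Then there is an admissible $s\in T$ of order $|D|$ such that $s^a\sim s^{\chi_D(a)}$ for all $a\in(\ZZ/D\ZZ)^\times$. For $D=-4$, we may take $C_G(s)$ to be a Levi subgroup of type $D_5$.
\end{lemma}
\begin{proof}
First suppose that $D\neq-19$, and let $\zeta\in k^\times$ have order $|D|$. We take $s=\operatorname{diag}(\zeta^{a_1},\dots,\zeta^{a_6})$ in the subgroup $\SL_6$ of $G$ whose roots are those orthogonal to $\beta$. After possibly replacing $V$ by its dual, the eigenvalues of $s$ on $V$ have the exponents $a_i+a_j$ for $i<j$ and, twice each, $-a_i$. The values of the roots have the exponents $0$, $a_i-a_j$, and $a_i+a_j+a_l$ for $i<j<l$. In the following table, a superscript is the multiplicity of each of the exponents it is attached to.
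\[
\begin{array}{r|l|l}
D & (a_1,\dots,a_6) & \text{exponents on }V\\ \hline
-4 & (1,1,1,1,2,2) & (0)^1,\ (2)^{10},\ (3)^{16}\\
-7 & (1,1,2,2,4,4) & (1,2,4)^1,\ (3,5,6)^8\\
-8 & (1,1,3,3,4,4) & (0,2,6)^1,\ (4,5,7)^8\\
-11 & (0,1,3,4,5,9) & (0,1,3,4,5,9)^2,\ (2,6,7,8,10)^3\\
-15 & (1,2,4,8,5,10) & (0)^1,\ (3,6,9,12)^2,\ (5,7,10,11,13,14)^3\\
-20 & (1,3,7,9,10,10) & (0,4,8,12,16)^1,\ (11,13,17,19)^4,\ (10)^6
\end{array}
\]
In each row, multiplication by an element of $\ker\chi_D$ permutes the $a_i$ modulo $D$. Hence $s^a\sim s^{\chi_D(a)}$.

Condition (a) is automatic for odd $D$. For even $D$, no difference of two entries and no sum of three entries is congruent to $D/2$. No row of the last column is stable under negation, so (c) holds for $c=1$. If $3\nmid D$ and $\operatorname{char}k\neq3$, then all eigenvalues have order prime to $3$, which gives (b) and the rest of (c). If $D=-15$, then these follow because the eigenvalue $1$ has multiplicity $1$ while the other two cube roots of unity have multiplicity $3$. If $\operatorname{char}k=3$, then $Z$ is trivial and (b) holds because $1$ is a simple eigenvalue. For $D=-4$, exactly $40$ roots are trivial on $s$, so they form a system of type $D_5$.

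Now let $D=-19$. There is a $w\in W$ with characteristic polynomial $t^6+t^3+1$. The integer $4$ is a root of this polynomial modulo $19$ and generates $\ker\chi_D$. So there is an $s\in T$ of order $19$ with $w(s)=s^4$, and $s^a\sim s^{\chi_D(a)}$ for all $a$.

We claim that no weight of $V$ is trivial on $s$. Otherwise its whole $w$-orbit is, and this orbit contains six independent weights since $t^6+t^3+1$ is irreducible over $\QQ$. The weights of $V$ have squared length $4/3$ and the weight lattice has discriminant $1/3$. By Hadamard's inequality, the six weights span a sublattice of index at most $\sqrt3\,(4/3)^3<19$. This is impossible since $s$ has order $19$.

The $27$ eigenvalues of $s$ thus consist of $b$ copies of the nine quadratic residues and $b'$ copies of the nine non-residues, with $b+b'=3$. So $b\neq b'$, and (a), (b) and (c) follow as before.
\end{proof}

\section{Proof of main theorems}\label{S:proofs}

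\subsection{Descent to $\QQ$}\label{SS:descent}
Let $Y_0:=\PP^1_\QQ-\{0,1,\infty\}$. Its geometric fundamental group $\Delta$ is the free profinite group on inertia generators $\delta_0$ and $\delta_\infty$ at $0$ and $\infty$, chosen so that $\delta_1:=\delta_0\delta_\infty$ generates an inertia group at $1$.

Let $k$ be $\Fbar_p$ or $\Qbar_\ell$. Take $D$ and $s$ as in Lemma~\ref{L:torsion}, and fix $(x,y)\in\calP(s)$. Conjugation by an outer element carries the $G$-class of $s$ to that of $s^{-1}$, and these classes are distinct by condition (c). With Proposition~\ref{P:rigid}, we find that
\begin{equation}\label{E:torsor}
\Ghat\text{ acts simply transitively on }\calP(s)\sqcup\calP(s^{-1}).
\end{equation}

\begin{lemma}\label{L:descent}
There is a unique continuous homomorphism $\varrho\colon\pi_1(Y_0)\to\Ghat(k)$ with $\varrho(\delta_0)=x$ and $\varrho(\delta_\infty)=y$. The double cover $Y\to Y_0$ corresponding to $\varrho^{-1}(G)$ depends only on $D$, and $Y$ is open in $\PP^1_\QQ$.
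\end{lemma}
\begin{proof}
We first define $\varrho$ on $\Delta$. If $k=\Fbar_p$, then $\langle x,y\rangle$ is finite and there is nothing to check. Let $k=\Qbar_\ell$. By Lemma~\ref{L:big}(i) over $\Fbar_\ell$, some $G(\overline\ZZ_\ell)$-conjugate of $\tau u_\beta(1)$ has big reduction. The big cell is an open subscheme isomorphic to $U\times\theta T\times U$, so $\calC_2$ contains an element $mn$ with $m\in\theta T$ and $n\in U$ both integral. By Proposition~\ref{P:rigid}(ii), $(x,y)$ is conjugate to the integral pair $(ms^{-1},mn)$. Hence $\langle x,y\rangle$ has compact closure and $\varrho|_\Delta$ exists.

Take any $\gamma\in\pi_1(Y_0)$, and let $a\in\widehat\ZZ^\times$ be its image under the cyclotomic character. Each $\gamma\delta_i\gamma^{-1}$ is conjugate in $\Delta$ to $\delta_i^a$. We have $x^a=x$ and $y^a\in\calC_2$, and the semisimple part of $(xy)^a$ is conjugate to $s^{\chi_D(a)}$. So the pair $(\varrho(\gamma\delta_0\gamma^{-1}),\varrho(\gamma\delta_\infty\gamma^{-1}))$ lies in $\calP(s^{\pm1})$. By (\ref{E:torsor}), it is the conjugate of $(x,y)$ by a unique element of $\Ghat$, which we call $\varrho(\gamma)$. Uniqueness shows that $\varrho$ is a homomorphism and is the only extension of $\varrho|_\Delta$. It is continuous because the pair depends continuously on $\gamma$ and, in characteristic $0$, the orbit map is an isomorphism onto the orbit.

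If $\gamma\delta_1\gamma^{-1}=h\delta_1^ah^{-1}$ with $h\in\Delta$, then the image of $\varrho(\gamma)$ in $\Ghat/G=\{\pm1\}$ is $\chi_D(a)$ times that of $\varrho(h)$. So $Y$ depends only on $D$. The cover $Y\to Y_0$ is ramified exactly at $0$ and $\infty$, so its function field is $\QQ(\sqrt{ct})$ for some $c\in\QQ^\times$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:finite}}
Take $D\in\calD$ with $p\nmid D$ and set $\varepsilon:=\chi_D(p)$. When $p=3$, both signs are attained with $D\in\{-4,-8\}$, so we may assume that Lemma~\ref{L:torsion} applies with $k=\Fbar_p$. Take $s$, $(x,y)$ and $\varrho$ as above and set $\Gamma:=\langle x,y\rangle$.

Let $F_0$ be the standard $p$-power Frobenius of $\Ghat$. The pair $(F_0(x),F_0(y))$ lies in $\calP(s^p)=\calP(s^\varepsilon)$. So there is a $g\in\Ghat$, lying in $G$ if and only if $\varepsilon=1$, such that the map $F(h):=gF_0(h)g^{-1}$ fixes $x$ and $y$. By Lang's theorem, $F$ is conjugate under $G$ to $F_0$ or to $\tau F_0$. Thus $G^F$ is the simply connected group $E_6(p)$ if $\varepsilon=1$, and ${}^2E_6(p)$ if $\varepsilon=-1$. Proposition~\ref{P:generate} and Lemma~\ref{L:finite} give $\Gamma\cap G=G^F$.

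If $h\in G$ normalizes $\Gamma$, then $h^{-1}F(h)$ centralizes $\Gamma$ and is hence trivial. The group $\varrho(\pi_1(Y))$ normalizes $\Gamma=\varrho(\Delta)$, so it lies in $G^F$. Therefore, the arithmetic and geometric fundamental groups of $Y$ both have image $G^F$. This gives a regular extension of the rational function field $\QQ(Y)$ with Galois group $G^F$. The simple group is the quotient of $G^F$ by its center. \qed

\subsection{Proof of Theorem~\ref{T:system}}
Take $D=-4$, the element $s\in T(\Qbar)$ from Lemma~\ref{L:torsion}, and a pair $(x,y)\in\calP(s)$ defined over $\Qbar$. For each finite place $\lambda$ of $\Qbar$, Lemma~\ref{L:descent} gives
\[
\varrho_\lambda\colon\pi_1(Y_0)\to\Ghat(\Qbar_\lambda).
\]
The group $\varrho_\lambda(\Delta)$ is Zariski dense by Proposition~\ref{P:generate}.

We compare the $\varrho_\lambda$ by combining rigidity with companions, in the manner of Esnault and Groechenig \cite{EG} and of Klevdal and Patrikis \cite{KP}. We need two facts about a smooth connected curve $C$ over $\FF_q$ and places $\lambda_0,\lambda\nmid q$.
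\begin{enumerate}
\item[(A)] Let $\varrho\colon\pi_1(C)\to\Ghat(\Qbar_{\lambda_0})$ be continuous with dense image. Then there is a continuous $\varrho'\colon\pi_1(C)\to\Ghat(\Qbar_\lambda)$ such that every $G$-invariant regular function on $\Ghat_\Qbar$ takes the same algebraic value on $\varrho(\Frob_v)$ and $\varrho'(\Frob_v)$ for all closed points $v$ \cite[Theorem~1.4.1]{Dr}. The sheaves attached to representations of $\Ghat$ are pure of weight $0$ \cite[Th\'eor\`eme~VII.6]{Laf}.
\item[(B)] Two pure lisse sheaves on $C$ with the same characteristic polynomials of Frobenius have isomorphic Frobenius semisimple Weil--Deligne representations at each puncture; see \cite[Th\'eor\`eme~9.8]{De73} and \cite[1.8.4]{De80}.
\end{enumerate}

\begin{lemma}\label{L:companions}
There is an integer $N_0$ such that for all primes $q\nmid N_0$ and all $\lambda\nmid q$, the restriction of $\varrho_\lambda$ to $\pi_1(Y_{0,\QQ_q})$ factors through the tame fundamental group of $Y_{0,\FF_q}$. The resulting representations for different $\lambda$ are related as in {\rm(A)}.
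\end{lemma}
\begin{proof}
Fix a place $\lambda_0$. The order of the compact Lie group $\varrho_{\lambda_0}(\Delta)$ is divisible by only finitely many primes; let $N_0$ be their product, which is even. Take $q\nmid N_0$. By Grothendieck's specialization theorem \cite[XIII]{SGA1}, $\varrho_{\lambda_0}|_\Delta$ factors through the tame geometric fundamental group in characteristic $q$. The kernel of $\pi_1(Y_{0,\QQ_q})\to\pi_1^{\mathrm{tame}}(Y_{0,\FF_q})$ acts trivially on that group, so its image centralizes $x$ and $y$ and is trivial. This proves the first assertion for $\lambda_0$.

Let $\varrho'$ be the companion at $\lambda$ given by (A). It is tame by (B), so we can pull it back to $\pi_1(Y_{0,\QQ_q})$. Set $x':=\varrho'(\delta_0)$ and $y':=\varrho'(\delta_\infty)$. There are two classes of outer involutions, those of $\theta$ and $\tau$, with traces $-6$ and $26$ on $\g$. So (B) shows that $x'\sim\theta$ and $y'_s\sim\tau$, and that $y'$ has a centralizer of dimension $36$. The only unipotent class of dimension $16$ in $F_4$ is that of the long root elements, so $y'\in\calC_2$. Applying (B) on the double cover to all representations of $G$, we find that $(x'y')_s\sim s$.

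Therefore, $(x',y')\in\calP(s)$. After conjugating by $G$, the representations $\varrho'$ and $\varrho_\lambda$ agree on $\Delta$. By (\ref{E:torsor}), they then agree on $\pi_1(Y_{0,\QQ_q})$.
\end{proof}

We now choose a point $P\in Y(\QQ)$ and let $\rho_\lambda\colon\Gal_\QQ\to G(\Qbar_\lambda)$ be the specialization of $\varrho_\lambda$ at $P$. The group $\varrho_{\lambda_0}(\pi_1(Y))$ has open Frattini subgroup. So by Serre's form of Hilbert's irreducibility theorem \cite[\S10.6]{Se97}, it equals the image of $\rho_{\lambda_0}$ for all $P$ outside a thin set. Fix two primes $q_1,q_2\nmid N_0$ that split in the fiber of the completed double cover above $t=1$. The complement of a thin set is dense in $Y(\QQ_{q_1})\times Y(\QQ_{q_2})$, so we may also require that $t(P)-1$ has positive valuation at $q_1$ and $q_2$.

Let $N$ be a multiple of $N_0$ such that $t(P)$ and $t(P)-1$ are units in $\ZZ[1/N]$. By Lemma~\ref{L:companions}, the representation $\rho_\lambda$ is unramified away from $N\ell$ and part (ii) of the theorem holds. By (A), the Frobenius eigenvalues on $V$ have complex absolute value $1$.

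We next finish the proof of (i). Petrov \cite[Theorem~1]{Pet} has shown that a geometrically irreducible $\Qbar_\ell$-local system on a smooth variety over $\QQ_\ell$ becomes de Rham after twisting by a character $\psi$ of $\Gal(\Qbar_\ell/\QQ_\ell)$. We apply this to $\varrho_\lambda$ and the irreducible representation of $\Ghat$ induced from $V$. Taking the stalk at $P$, we find that $V\otimes\psi$ and $V^*\otimes\psi$ are de Rham. Their tensor product contains $\psi^2$, and the first has determinant $\psi^{27}$. So $\psi$ is de Rham, and hence so is the faithful representation $V$.

It remains to prove (iii). Let $M$ be the Zariski closure of the image of $\rho_\lambda$. The Frobenius classes are dense in $T/W$, because this holds for $\lambda_0$. Hence $M$ contains a maximal torus of $G$.

We claim that $M$ lies in no proper parabolic subgroup. Otherwise, a non-trivial character of that subgroup gives a de Rham character of $\Gal_\QQ$ of infinite order. By the Kronecker--Weber theorem, it is the product of a character of finite order and a non-zero power of the cyclotomic character. But its values at Frobenius elements are monomials in the eigenvalues on $V$, and so have absolute value $1$. This proves the claim. By the Borel--Tits theorem, $M^\circ$ is reductive. It is not a Levi subgroup of type $D_5$, since such a group is its own normalizer.

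Choose $i\in\{1,2\}$ with $\lambda\nmid q_i$. Since $t(P)$ reduces to $1$ modulo $q_i$ and $\varrho_\lambda$ is tame there, the image under $\rho_\lambda$ of an inertia group at $q_i$ contains a $\Ghat$-conjugate of a positive power of $xy$. By Proposition~\ref{P:rigid}(iii), the group $M^\circ$ thus contains a regular unipotent element of a Levi subgroup of type $D_5$. This element has a Jordan block of size $11$ on the half-spin summand of $V$.

Every proper connected reductive subgroup of rank $6$, other than those of type $D_5$, lies in one with root system $A_1A_5$, $A_2^3$ or $D_4$. The unipotent elements of these groups have Jordan blocks on $V$ of size at most $9$, $5$ and $7$, respectively. We conclude that $M=G$. \qed

\end{document}
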